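\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bc}{\mathbf c}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Infinitely many solutions in low dimensions]{Critical equations involving the fractional Laplacian: infinitely many solutions below the compactness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
{\bf Abstract.} We study the problem $(-\Delta)^\alpha u=|u|^{2^*_\alpha-2}u+\lambda u$, with Dirichlet conditions, on an arbitrary smooth bounded domain of $\R^N$. Yan, Yang and Yu found infinitely many solutions when $N>6\alpha$. We obtain infinitely many solutions when $N\ge3$ and $4\alpha\le N<6\alpha$. Every $\lambda>0$ is allowed, except for eigenvalues when $4\alpha<N\le2(1+\sqrt2)\alpha$. The case $\alpha=1$ is included, so the classical Brezis--Nirenberg problem has infinitely many solutions in dimensions four and five, for every domain and every $\lambda>0$. For $N=6\alpha\ge4$ we treat small $\lambda$.

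\smallskip
{\bf Key words:} fractional Laplacian, critical exponent, infinitely many solutions, Conley index.
\end{quote}

\section{Introduction}

Let $\Omega\subset\R^N$ be a smooth bounded domain, $0<\alpha\le1$, $N>2\alpha$ and $\lambda>0$. Our subject is the problem
\begin{equation}\label{P}
(-\Delta)^\alpha u=|u|^{2^*_\alpha-2}u+\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad 2^*_\alpha=\frac{2N}{N-2\alpha}.
\end{equation}
The operator is the spectral one. If $(\lambda_k,\varphi_k)$ are the $L^2$-normalized Dirichlet eigenpairs of $-\Delta$ and $u=\sum u_k\varphi_k$, then $(-\Delta)^\alpha u=\sum\lambda_k^\alpha u_k\varphi_k$. Solutions are the critical points of
\[
I(u)=\frac12\|u\|_H^2-\frac\lambda2\int_\Omega u^2-\frac1{2^*_\alpha}\int_\Omega|u|^{2^*_\alpha}
\]
on the space $H$ where $\|u\|_H^2=\sum\lambda_k^\alpha u_k^2$ is finite.

For $\alpha=1$ the problem goes back to Brezis and Nirenberg \cite{BN}. Devillanova and Solimini \cite{DS} proved that bounded sets of solutions of the subcritical approximations are compact when $N\ge7$, and deduced that there are infinitely many solutions; see also \cite{SZ}. For $\alpha<1$, positive solutions were found in \cite{T,BCPS}. Yan, Yang and Yu \cite{YYY} established compactness, and hence infinitely many solutions, for $N>6\alpha$; see also Choi and Seok \cite{CS}.

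Much less is known for $N\le6\alpha$, even if $\alpha=1$. Infinitely many solutions have been found on symmetric domains, by Fortunato and Jannelli \cite{FJ} for $N\ge4$ and by Sun, Wei and Yang \cite{SWY} on the three-dimensional ball. On general domains the known lower bounds are finite, such as the $(N+1)/2$ pairs of Clapp and Weth \cite{CW} when $N\ge4$ and $\lambda$ is not an eigenvalue. For $N=4$, the existence of one nontrivial solution at every eigenvalue is a recent result of He, Liu, Wei and Wu \cite{HLWW}. The existence of infinitely many (sign-changing) solutions on a general domain with $N\le6$ is listed as Open Question 4 in \cite{LVWW}.

We prove the following two theorems.

\begin{Theorem}\label{T1}
Let $N\ge3$, $0<\alpha\le1$, $4\alpha\le N<6\alpha$ and $\lambda>0$. If $4\alpha<N\le2(1+\sqrt2)\alpha$, assume that $\lambda$ is not an eigenvalue of $(-\Delta)^\alpha$. Then \eqref{P} has infinitely many solutions. In particular, this holds for every $\lambda>0$ when $\alpha=1$ and $N\in\{4,5\}$.
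\end{Theorem}

\begin{Theorem}\label{T2}
If $N=6\alpha\ge4$, there is $c_N>0$ such that \eqref{P} has infinitely many solutions for $0<\lambda<c_N\lambda_1^\alpha$.
\end{Theorem}

Both follow from a gluing result. Let $E_0$ be the energy of the standard bubble, and let $C_*(I,w)$ be the critical groups of $I$ at $w$, with $\Z_2$ coefficients.

\begin{Theorem}\label{T3}
Let $N\ge3$, $\frac12<\alpha\le1$, $4\alpha\le N\le6\alpha$ and $\lambda>0$. Assume one of the following.
\begin{itemize}
\item[(I)] $w\ne0$ is an isolated solution of \eqref{P} with $C_*(I,w)\neq0$. If $N=6\alpha$, also $\lambda\le\ve_0\|w\|_\infty$, where $\ve_0>0$ depends only on $N$.
\item[(II)] $w=0$, $N=4\alpha$, and $\lambda$ is an eigenvalue of $(-\Delta)^\alpha$.
\end{itemize}
Then for every large integer $m$, \eqref{P} has a sign-changing solution $u_m$, and $I(u_m)=I(w)+mE_0+o(1)$.
\end{Theorem}

One would like to have infinitely many solutions for all $N>2\alpha$ and $\lambda>0$. We do not reach this. Within $N\le6\alpha$, we leave open $N\le2$, $N<4\alpha$, the eigenvalues excluded in Theorem \ref{T1}, and the cases of $N=6\alpha$ outside Theorem \ref{T2}.

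Our starting point is the crown of del Pino, Musso, Pacard and Pistoia \cite{DMPP}: a negative bubble on the sphere, with $m$ small positive bubbles along a great circle. We let $w$, together with the whole domain $\Omega$, take the place of \emph{one of the small bubbles}. Seen from $\Omega$, the rest of the crown is a cluster that shrinks to a point. The term $\lambda u$ fixes the position of this point.

The difficulty is that no symmetry survives, so all the bubbles must be balanced uniformly in $m$. We compute the forces by local Pohozaev identities and conclude with the Conley index. We draw on several earlier ideas. The number of bubbles serves as the parameter in \cite{WY}. The Fourier analysis of the ring is due to Musso and Wei \cite{MW}, and inverted crowns were used for \eqref{P} in \cite{SWY}. Pohozaev identities enter a reduction in \cite{PWY}. Bubbles are glued to degenerate solutions in \cite{RV} and to small eigenfunctions in \cite{IV}.

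Section 2 describes the background and the ring. Section 3 contains the integral estimates and the reduction, Section 4 the Pohozaev identities, and Section 5 the proofs of the theorems. A linear problem is solved in Appendix A, and the energy of the ring is analyzed in Appendix B.

From now on $N\ge3$, $\frac12<\alpha\le1$ and $4\alpha\le N\le6\alpha$. We write
\[
\cA=(-\Delta)^\alpha,\quad s=N-2\alpha>1,\quad a=\frac s2,\quad p=2^*_\alpha,\quad q=p-2=\frac{4\alpha}s\in[1,2],\quad f(u)=|u|^qu.
\]
Constants $C,c$ do not depend on $m$, and $C_0$ depends only on $N,\alpha$. Limits and $o(\cdot)$ refer to $m\to\infty$ and are uniform in all parameters.

\section{Preliminaries}

\subsection{The Green function and the bubble}
The kernel of $\cA^{-1}$ is $G=\Gamma-\cH$, where $\Gamma(y,y')=\gamma|y-y'|^{-s}$ is the Riesz kernel. The same letters denote the integral operators. Subordination to the heat kernel gives $0\le G\le\Gamma$. It also shows that each $y$-derivative of $\cH(y,y')$ is bounded for $y$ in a compact subset of $\Omega$, uniformly in $y'\in\Omega$. Since $2\alpha>1$, $\nabla\Gamma$ is locally integrable. By the usual bootstrap, solutions of \eqref{P} are continuous on $\overline\Omega$, vanish on $\partial\Omega$, and are smooth where they are nonzero.

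Fix $\sigma>0$ so that $U(Y)=\sigma\,(2/(1+|Y|^2))^a$ solves $U=\Gamma U^{p-1}$ in $\R^N$. Then $E_0=\frac\alpha N\int U^p$. Put $Z_0=Y\cdot\nabla U+aU$ and $Z_k=\partial_kU$. These functions span the bounded solutions of $\psi=\Gamma(f'(U)\psi)$ \cite{DPS,BE}. Let $\kappa=(\kappa_0,\dots,\kappa_N)$ be $(Z_0,\dots,Z_N)$ multiplied by a nonzero radial cutoff function $\ge0$ supported in the unit ball. The matrix $(\int\kappa_kZ_l)$ is invertible. Testing with $f'(U)Z_l$, we see that
\begin{equation}\label{nd}
\psi\in L^\infty,\quad\psi=\Gamma\big(f'(U)\psi+\bc\cdot\kappa\big),\quad\int\kappa\psi=0\qquad\Longrightarrow\qquad\bc=0,\ \psi=0.
\end{equation}

Under a conformal change of variables we multiply \emph{functions} by the $a$-th power of the conformal factor, and \emph{sources} by its $(N-a)$-th power. This preserves $\Gamma$, $f$ and the pairing of sources with functions. For a conformal Killing field $X$ let $\cL_Xu=X\cdot\nabla u+\frac aN(\dv X)u$. If $h$ is bounded with compact support, then
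\begin{equation}\label{conf}
\int h\,\cL_X\Gamma h=0.
\end{equation}
To see this, symmetrize the double integral and use
\[
2N(X(y)-X(y'))\cdot(y-y')=(\dv X(y)+\dv X(y'))|y-y'|^2.
\]

\subsection{The background}
The next lemma follows the linking argument of \cite{CFP}.

\begin{Lemma}\label{link}
Suppose that $\lambda$ is not an eigenvalue or that $N>2(1+\sqrt2)\alpha$. If \eqref{P} has finitely many solutions, then some solution $w\ne0$ has $C_*(I,w)\ne0$.
\end{Lemma}

\begin{proof}
Since $G\le\Gamma$, the sharp inequality of \cite{L} gives $\|u\|_H^2\ge(\int U^p)^{2\alpha/N}\|u\|_p^2$. The Brezis--Lieb lemma then yields the Palais--Smale condition below $E_0$, as in \cite{BN}.

Let $E^-$ be spanned by the $\varphi_k$ with $\lambda_k^\alpha\le\lambda$. Then $I\le0$ on $E^-$, and $I\ge c>0$ on a small sphere of $(E^-)^\perp$. Let $U_\epsilon$ be the bubble of scale $\epsilon$ at a fixed point of $\Omega$, and let $P=GU_\epsilon^{p-1}=U_\epsilon+O(\epsilon^a)$. Both $\|P\|_H^2$ and $\int P^p$ equal $\int U^p+O(\epsilon^s)$. Also $\int P^2\ge c\epsilon^{2\alpha}$, with an extra factor $|\log\epsilon|$ if $N=4\alpha$.

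For $\psi\in E^-$ and $T\ge0$, the inequality $|b_1+b_2|^p\ge|b_1|^p+pf(b_1)b_2+c|b_2|^p$ gives
\[
I(\psi+TP)\le I(TP)+C(T+T^{p-1})\epsilon^a\|\psi\|-c\|\psi\|^p-c'\|\psi\|^2,
\]
where $c'\ge0$, and $c'>0$ if $\lambda$ is not an eigenvalue. Hence
\[
\sup_{E^-+\R_+P}I\le E_0-c\lambda\int P^2+C\epsilon^\nu,
\]
with $\nu=s$ if $c'>0$, and $\nu=Ns/(N+2\alpha)$ in any case. The second exponent exceeds $2\alpha$ exactly when $N>2(1+\sqrt2)\alpha$. So the supremum is less than $E_0$ for small $\epsilon$. The homological linking theorem \cite[Ch.~II, \S1]{Ch} now gives a critical point $w$ with $0<I(w)<E_0$ and $C_{\dim E^-+1}(I,w)\ne0$.
\end{proof}

Let $w$ be as in Theorem \ref{T3}, and let $e=(e_1,\dots,e_n)$ be an $L^2$-orthonormal basis of $\ker I''(w)$. If $n=0$, omit $e$ and $\xi$ below. For $\xi\in\R^n$ with $|\xi|\le r_0$ small, the implicit function theorem in $L^\infty$ gives $w_\xi$ and $b(\xi)$, of class $C^1$ in $\xi$, such that
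\[
\cA w_\xi=f(w_\xi)+\lambda w_\xi+b(\xi)\cdot e,\qquad\int e\,(w_\xi-w)=\xi.
\]
The function $I_w(\xi)=I(w_\xi)$ has gradient $b(\xi)$. Moreover
\begin{equation}\label{nd0}
\psi\in L^\infty,\quad\cA\psi=(f'(w_\xi)+\lambda)\psi+\bc\cdot e,\quad\int e\psi=0\qquad\Longrightarrow\qquad\bc=0,\ \psi=0.
\end{equation}

For a large integer $m$ set
\[
\ell=\frac{2\pi}m,\qquad t=\Big(\sum_{k=1}^{m-1}\big(2\sin\tfrac{k\ell}2\big)^{-s}\Big)^{-1}\sim\frac{\ell^s}{2\zeta},\qquad\zeta=\sum_{k\ge1}k^{-s}.
\]
Let $L=\log m$ if $N=4\alpha$, and $L=1$ otherwise. The cluster will be centered at a point $x$, and $(\xi,x)$ will range over the following compact set $\cB$.

\emph{Case} (I). We may assume $\max w=\|w\|_\infty$. Choose a regular value $\beta\in(\frac12\max w,\max w)$ of $w$, and let $D=\{w\ge\beta\}$. Decrease $r_0$ so that $0$ is the only critical point of $I_w$ in $\{|\xi|\le r_0\}$, and so that for all such $\xi$,
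\[
w_\xi\ge\tfrac12\max w\ \text{ on }D,\qquad\nabla w_\xi\cdot\nabla w>0\ \text{ on }\partial D.
\]
Put $\cB=\{|\xi|\le r_0\}\times D$. By the shifting theorem \cite[Ch.~I, \S5]{Ch}, $C_*(I_w,0)$ is $C_*(I,w)$ shifted by the Morse index. So $C_*(I_w,0)\ne0$.

\emph{Case} (II). Here $f(u)=u^3$, and
\[
w_\xi=\xi\cdot e+O(|\xi|^3),\qquad\partial_\xi w_\xi=e+O(|\xi|^2),\qquad b(\xi)=-\int w_\xi^3\,e.
\]
The first two estimates hold in $L^\infty$ and in $C^3_{\rm loc}$. Write $\xi=\nu\bar\xi$ with $\nu>0$ and $\|\bar\xi\cdot e\|_4=1$. Choose a regular value $\beta\in(0,\max\Psi)$ of the smooth function $\Psi(\bar\xi,x)=\bar\xi\cdot e(x)$. Put
\[
\cB=\{t^{2/5}\le\nu\le t^{1/4}\}\times\{\Psi\ge\beta\}.
\]

In both cases write $A=w_\xi(x)$. On a ball $|y-x|\le2r_1$ of fixed radius, $w_\xi/A$ is bounded in $C^3$, while $e$ and $\partial_\xi w_\xi$ are bounded in $C^2$. Also $\|w_\xi\|_\infty+|b(\xi)|\le CA$.

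\subsection{The ring}
Consider sequences $z=(\tau_j,\vartheta_j,\eta_j)_{j\in\Z_m}$ with values in $\R\times\R\times\R^{N-1}$ such that $\sum\vartheta_j=0$ and $\sum\eta_je^{\pm ij\ell}=0$. Write $\vartheta'_j=\vartheta_{j+1}-\vartheta_j$ and $\eta'_j=\eta_{j+1}-\eta_j$. Let $\|z\|_\infty$ be the maximum, and $\|z\|_1$ the sum, over $j$ of
\[
|\tau_j|+|\vartheta'_j|+|\eta'_j|+\ell|\eta_j|.
\]
Note that $|\vartheta_j|+|\eta_j|\le C_0\|z\|_1$. For $\|z\|_\infty\le\ve_1$, a small constant depending only on $N$, set
\[
t_j=t(1+\tau_j),\qquad\bar\omega_j=\big(\sqrt{1-\ell^2|\eta_j|^2}\,e^{i\ell(j+\vartheta_j)},\ \ell\eta_j\big)\in S^N\subset\mathbb C\times\R^{N-1}.
\]
Let $\omega_0=(1,0)$, and let $O_z$ be a rotation, depending smoothly on $\bar\omega_0$, that sends $\bar\omega_0$ to $\omega_0$. For $O$ in the stabilizer $SO(N)$ of $\omega_0$, put $\omega_j=OO_z\bar\omega_j$. The parameter set is
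\[
\cP=\cB\times SO(N)\times\{\|z\|_\infty\le\ve_1\}.
\]

The map $(O,z)\mapsto((t_j)_{j\ge0},(\omega_j)_{j\ge1})$ is a submersion. Indeed, at $z=0$ the infinitesimal rotations of $S^N$ generate the omitted Fourier modes of $\vartheta$ and $\eta$. At other $z$ they generate these modes up to an error $O(\ve_1)$, uniformly in $m$.

Let $\varrho_j=|\omega-\omega_j|$ and $\varrho=\min_j\varrho_j$, and let $kB_j=\{\varrho_j<k\ell/8\}$. We write $|j|$ for the distance from $j$ to $m\Z$. Then $|\omega_j-\omega_k|$ is comparable to $\ell|j-k|$, and is at least $0.9\,\ell$ for $j\neq k$.

Define $\mu$ and $\delta_j$ by
\begin{equation}\label{mu}
(2\mu)^aA=\sigma t_0,\qquad\delta_0=\mu,\qquad(4\delta_j)^a=t_j\quad(1\le j<m).
\end{equation}
Let $\ve_*=\lambda/\|w\|_\infty$ if $N=6\alpha$, and $\ve_*=0$ otherwise. In both cases,
\begin{equation}\label{sizes}
\mu\ge c\ell^2,\quad\bar r:=\mu/\ell\to0,\quad\mu^a=o(A),\quad\mu^s=o(t),\quad\lambda\mu^{2\alpha}L\le(C_0\ve_*+o(1))\,t.
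\end{equation}

Call $Y=(y-x)/\mu$ the chart $*$. Identify it with $S^N\setminus\{\omega_0\}$ by stereographic projection. The conformal factor is
\[
J=\frac{2\mu}{\mu^2+|y-x|^2}=\frac{\varrho_0^2}{2\mu}.
\]
Hats denote objects transplanted to the sphere. Thus $\hat u=J^{-a}u$ for functions, $\hat h=J^{a-N}h$ for sources, and $\hat\Gamma(\omega,\omega')=\gamma|\omega-\omega'|^{-s}$. The coefficient $\lambda$ becomes $\lambda J^{-2\alpha}$, and $U$ becomes the constant $\sigma$. We have $\varrho_0\ge c\mu$ on $\hat\Omega$. The complement of $B_0$ lies in $\{|y-x|\le16\bar r\}$, and $B_0$ lies in $\{|y-x|\ge15\bar r\}$.

For $1\le j<m$, chart $j$ is the stereographic chart centered at $\omega_j$, divided by $\delta_j$. It is defined up to $O(N)$. Transplanting $U$ from this chart gives
\[
U_j=\sigma\Big(\frac{\delta_j}{\delta_j^2+(1-\delta_j^2)\varrho_j^2/4}\Big)^a=\hat\Gamma U_j^{p-1}.
\]
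Sums involving $U_j$ run over $1\le j<m$. The index $0$ belongs to the background, since $\hat w_\xi=\sigma t_0\varrho_0^{-s}\,w_\xi(y)/A$. Where $\varrho_j=\varrho$ we have
\begin{equation}\label{sum}
\sum_{k\ne j}U_k\le C_0\Big(1+\frac\varrho\ell\Big)^{1-s},\qquad U_j\le C_0\Big(\frac\ell{\ell^2+\varrho_j}\Big)^s,\qquad|\hat w_\xi|\le C\Big(\frac\ell{\varrho_0}\Big)^s.
\end{equation}

\section{Integral estimates and reduction}

Let $u^{(j)}$ and $u^{(*)}$ be the expressions of a function $u$ in the charts. Given multipliers $\bc_j,\bc_*\in\R^{N+1}$, let $K_j$ be the source equal to $t\,\bc_j\cdot\kappa$ in chart $j$, and $K_*$ the source equal to $\bc_*\cdot\kappa$ in chart $*$. With $K=K_*+\sum_{j\ge1}K_j$ and $\bc_0\in\R^n$, we solve
\begin{gather}
\cA u=f(u)+\lambda u+K+(b(\xi)+\mu^a\bc_0)\cdot e,\label{eq}\\
\int\kappa\,(u^{(j)}-U)=0\ \ (1\le j<m),\qquad\int\kappa\,(u^{(*)}+U)=0,\qquad\int e\,(u-w)=\xi.\label{con}
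\end{gather}
Sources will be measured against the weight
\[
\cV=1+\sum_{j\ge1}\Big(\frac\ell{\ell^2+\varrho_j}\Big)^{4\alpha}1_{B_j}+\mathcal W,\qquad\mathcal W=J^{-2\alpha}\Big(1+\sum U_j1_{B_j}\Big)1_{\hat\Omega}.
\]
Call $h$ \emph{negligible} if $|h|\le C\cV$ and $h\to0$ in measure on $S^N$. Define $\Upsilon=(1+\varrho_j/\delta_j)^{-\alpha}$ where $\varrho_j=\varrho$. The goal of this section is the next proposition.

\begin{Proposition}\label{red}
For large $m$, \eqref{eq}--\eqref{con} has a solution $(u,\bc)$, of class $C^1$ in the parameters, with $\max|\bc|\le C$ and $\bc_*\to0$. Let $v=u-w_\xi$ and $g=\cA v$, with $g=0$ outside $\Omega$. Then
\begin{equation}\label{struct}
\hat g=\sum U_j^{p-1}-\sigma^{p-1}+R,\qquad\Big|\hat v-\sum U_j+\sigma\Big|\le C\Upsilon+o(1)\ \text{ on }\hat\Omega,
\end{equation}
where $R$ is negligible.
\end{Proposition}

We first estimate potentials.

\begin{Lemma}\label{wt}
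We have $\cV\le C+\cV^\sharp$ with $\int\cV^\sharp=o(t)$, and $\hat\Gamma\cV\le C$. If $h$ is negligible, then $\hat\Gamma|h|\le C\Upsilon+o(1)$ and
\begin{equation}\label{far}
\max_j\sup_{\{\varrho_j=\varrho\}}\hat\Gamma\big(|h|1_{S^N\setminus B_j}\big)\to0,\qquad\ell\sum_{j\ge1}\sup_{2B_j}\big|\nabla\hat\Gamma\big(h1_{S^N\setminus3B_j}\big)\big|\to0.
\end{equation}
\end{Lemma}

\begin{proof}
In case (I), $\cV$ is bounded outside the balls $B_j$. Since $s\le4\alpha$, on every $B_j$ it satisfies
\begin{equation}\label{core}
\cV\le C\delta_j^{-2\alpha}(1+\varrho_j/\delta_j)^{-4\alpha}.
\end{equation}
Take $\cV^\sharp=\cV1_{\cup B_j}$. Its integral is $O(m\ell^NL)=O(t\ell^{2\alpha-1}L)=o(t)$. The potential of the right side of \eqref{core} is at most $C(1+\varrho_j/\delta_j)^{-\alpha}$.

In case (II), the same statements hold for $\cV-\mathcal W1_{S^N\setminus B_0}$, and we add $\mathcal W$ to $\cV^\sharp$. Now $s=2\alpha$, $J^{-2\alpha}\le CA^{-2}(\ell/\varrho_0)^{4\alpha}$ and $A^{-2}\le Ct^{-4/5}$. So $\int\mathcal W\le CA^{-2}t^2L=o(t)$. The part of $\mathcal W1_{S^N\setminus B_0}$ within distance $\ell$ of a point has potential $O(A^{-2}tL)=o(1)$ at that point.

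In both cases, the part of $\cV^\sharp$ at distance at least $\ell/8$ from a point has potential $O(\ell^{-s}\int\cV^\sharp)=o(1)$ there. Its contribution to the second quantity in \eqref{far} is also $O(\ell^{-s}\int\cV^\sharp)$, because
\[
\sum_{j:\,\omega'\notin3B_j}\ \sup_{\omega\in2B_j}|\omega-\omega'|^{-s-1}\le C\ell^{-s-1}.
\]
Finally, $|h|\le C\min(|h|,1)+C\cV^\sharp$. The kernels $\hat\Gamma$ and $|\nabla\hat\Gamma|$ are uniformly integrable, so their integrals against $\min(|h|,1)$ tend to zero uniformly. As $m\ell=2\pi$, all the claims follow.
\end{proof}

Let $h$ be a source on $\Omega$ with $|\hat h|\le C(\cV+\sum U_j^{p-1})$. Since $J^{-a}=(2\mu)^a\varrho_0^{-s}$,
\begin{equation}\label{mass}
\int_\Omega h=\gamma^{-1}(2\mu)^a\,\hat\Gamma\hat h(\omega_0),\qquad\|h\|_{1}\le C\mu^a,\qquad|h|\le C\mu^a|y-x|^{-s}\ \text{ on }B_0.
\end{equation}
Hence $\cH h=O(\mu^a)$, both in $L^\infty(\Omega)$ and in $C^1(\{|y-x|\le2r_1\})$. Therefore
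\begin{equation}\label{GG}
\hat G\hat h=\hat\Gamma\hat h-J^{-a}\cH h=\hat\Gamma\hat h+O\big((\mu/\varrho_0)^s\big)\quad\text{on }\hat\Omega.
\end{equation}

\begin{proof}[Proof of Proposition \ref{red}]
Let $\hat W=\hat w_\xi+\hat G(\sum U_j^{p-1}-\sigma^{p-1})$. By \eqref{GG},
\[
\hat W=\hat w_\xi+\sum U_j-\sigma+O((\mu/\varrho_0)^s)+o(1).
\]
By \eqref{sum}, $\hat W-U_j$ is bounded on $B_j$ for $j\ge1$, $\hat W-\hat w_\xi$ is bounded on $B_0\cap\hat\Omega$, and $\hat W$ is bounded elsewhere. Also $\hat W\to-\sigma$ in measure. In particular $V=f'(\hat W)+\lambda J^{-2\alpha}$ satisfies $|V|\le C\cV$.

For $u=W+\phi$, equation \eqref{eq} reads
\[
\hat\phi=\hat G\big(V\hat\phi+E+\mathcal N(\hat\phi)+\hat K+\mu^a\bc_0\cdot\hat e\big),
\]
where $\mathcal N(\hat\phi)=f(\hat W+\hat\phi)-f(\hat W)-f'(\hat W)\hat\phi$ and
\[
E=f(\hat W)-f(\hat w_\xi)+\lambda J^{-2\alpha}(\hat W-\hat w_\xi)-\sum U_j^{p-1}+\sigma^{p-1}.
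\]
The bounds on $\hat W$ show that $E$ is negligible. The constraints \eqref{con} take the form $\mathcal C\phi=d$ of Appendix A. The same bounds and \eqref{mass} give $\max|d|\le C$ and $d_*\to0$.

Let $\phi_1$ be the solution of Lemma \ref{lin} with data $(E,d)$. Then $|\hat\phi_1|\le C\Upsilon+o(1)$. For each fixed $T$, $\cV\to\infty$ uniformly on $\{\varrho_j\le T\delta_j\}\cap\hat\Omega$. So $\sup\cV^{-1/q}|\hat\phi_1|\to0$. For bounded $\hat\phi$,
\[
|\mathcal N'(\hat\phi)|\le C(1+|\hat W|)^{q-1}|\hat\phi|\le C\,\cV\cdot\cV^{-1/q}|\hat\phi|.
\]
By Lemma \ref{lin}, the equation for $\phi-\phi_1$ is therefore a contraction on a small fixed ball of $L^\infty(\hat\Omega)$. Its solution is $o(1)$, and so are its multipliers. This gives \eqref{struct}, by Lemma \ref{wt} and \eqref{GG}. For fixed $m$, the implicit function theorem gives the $C^1$ dependence.
\end{proof}

\section{Local Pohozaev identities}

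Let $F=I(u)$, where $u$ is given by Proposition \ref{red}. It is a $C^1$ function of $\xi$, $x$, $(t_j)_{j\ge0}$ and $(\omega_j)_{j\ge1}$, where $t_0$ and $\mu$ are related by \eqref{mu}. We compare $\tilde F=\gamma\sigma^{-2}F$ with
\[
\cF=\sum_{j\in\Z_m}t_j-\frac12\sum_{j\ne k}t_jt_k|\omega_j-\omega_k|^{-s}.
\]
With $\Phi_j=\sum_{k\ne j}t_k\varrho_k^{-s}-1$, we have $\partial_{t_j}\cF=-\Phi_j(\omega_j)$ and $\nabla_{\omega_j}\cF=-t_j\nabla\Phi_j(\omega_j)$. Put $M=\int_\Omega v^2$. Two propositions are proved in this section.

\begin{Proposition}\label{grad}
On $\cP$,
\[
\max_{j\in\Z_m}|\partial_{t_j}(\tilde F-\cF)|+\frac\ell t\sum_{j\ge1}|\nabla_{\omega_j}(\tilde F-\cF)|\le C_0\ve_*+o(1).
\]
\end{Proposition}

\begin{Proposition}\label{loc}
Consider a point of $\cP$ where the derivatives of $F$ in $O$ and $z$ vanish. There $\bc_j=0$ for $j\ge1$, and $|\bc_*|\le C\mu|\nabla_xF|$. For variations with $|\dot x|+|\dot\xi|/A\le1$,
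\begin{equation}\label{locf}
\dot F=b(\xi)\cdot\dot\xi+\frac{\alpha\lambda}a\,M\Big(\frac{\dot A}A+o(1)\Big).
\end{equation}
\end{Proposition}

Suppose that a variation of the parameters moves each chart $j\in\{*,1,\dots,m-1\}$ by the flow of a conformal Killing field $X_j$. Differentiating \eqref{con} gives $\int K_j(\dot u+\cL_{X_j}u)=0$ and $\int e\dot u=\dot\xi$. By \eqref{eq},
\begin{equation}\label{der}
\dot F=-\sum_j\int K_j\,\cL_{X_j}u+(b(\xi)+\mu^a\bc_0)\cdot\dot\xi.
\end{equation}

\begin{Lemma}\label{M}
We have $c\mu^{2\alpha}L\le M\le C\mu^{2\alpha}L$. If $N=6\alpha$ and $m$ is large, the upper bound holds with $C=C_0$. Moreover,
\begin{equation}\label{small}
\mu^s+t\bar r^2+\int v^2|y-x|=o(M).
\end{equation}
\end{Lemma}

\begin{proof}
We have $M=(2\mu)^{2\alpha}\int_{\hat\Omega}\varrho_0^{-4\alpha}\hat v^2$ and $\int_{B_j}U_j^2\le C_0\ell^{4\alpha}L$. With \eqref{struct} and \eqref{sum}, this gives the upper bound. If $N>4\alpha$, the term $C\Upsilon$ contributes only $o(\mu^{2\alpha})$.

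For a large fixed $T$, $|\hat v|\ge\sigma/2$ on $\{\varrho\ge T\ell\}$. For a larger fixed $T'$, this set covers half of each annulus $\{r\le\varrho_0\le2r\}$ with $T'\ell\le r\le\frac12$. This gives the lower bound.

It follows that $\mu^s=o(M)$ and $t\bar r^2\le C\mu^{2\alpha}\ell^{s-2\alpha}=o(M)$. For each fixed $r>0$, $|v|\le C_r\mu^a$ on $\{|y-x|\ge r\}$. So $\int v^2|y-x|\le rM+C_r\mu^s$, and \eqref{small} follows.
\end{proof}

Let $\rho=f(u)-f(w_\xi)-f'(w_\xi)v$. On $B_0$ we have $|v|\le C\mu^a|y-x|^{-s}\le CA$, so $|\rho|\le CA^{q-1}v^2$. Outside $B_0$, the function $\hat\rho-\sum U_j^{p-1}+\sigma^{p-1}$ is negligible. Using \eqref{mass} and \eqref{far}, we obtain
\begin{equation}\label{rho}
A\int_{B_0}|\rho|\le C\ell^NL=o(t),\qquad A\int_{B_0^c}|\rho|\le Ct,\qquad A\int_{B_0^c}\rho=\frac{\sigma^2}\gamma t_0\Phi_0(\omega_0)+o(t).
\end{equation}
These integrals are taken in the variable $y\in\Omega$. Let $\chi_0$ be a cutoff function equal to $1$ for $|y-x|\le r_1$ and supported in $|y-x|<2r_1$.

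\begin{Lemma}\label{poh}
If $X$ is a conformal Killing field on $\R^N$ with bounded coefficients, then
\begin{equation}\label{Poh}
\int K\cL_Xv=\int\chi_0\,\rho\,\cL_Xw_\xi+\frac{\alpha\lambda}N\int\chi_0(\dv X)v^2+O(\mu^s).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{mass}, $v-\Gamma(\chi_0g)=\Gamma((1-\chi_0)g)-\cH g$ is $O(\mu^a)$ in $C^1$ on the support of $\chi_0$. So \eqref{conf} gives $\int\chi_0g\,\cL_Xv=O(\mu^s)$. Now substitute
\[
g=f(u)-f(w_\xi)+\lambda v+K+\mu^a\bc_0\cdot e.
\]
The expression $Q=\frac1p|w_\xi+v|^p-\frac1p|w_\xi|^p-f(w_\xi)v$ is $p$-homogeneous in $(w_\xi,v)$, and $ap=N$. Hence
\[
\dv(QX)=(f(u)-f(w_\xi))\,\cL_Xv+\rho\,\cL_Xw_\xi.
\]
Also $v\,\cL_Xv=\frac12\dv(v^2X)-\frac\alpha N(\dv X)v^2$. Integrate by parts. The terms containing $\nabla\chi_0$ are $O(\mu^s)$. The term containing $e$ is $O(\mu^a\|v\|_1)=O(\mu^s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{grad}]
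\emph{The indices $j\ge1$.} Move only chart $j$, by a field $X$ of one of two kinds. Either $X$ is a rotation of $S^N$ with $|X|\le\ell$, or it is the dilation about $\omega_j$, for which $\dot t_j=at_j$. On $2B_j$ we have $|X|\le C_0\ell$ and $|\nabla X|\le C_0$.

Let $\chi$ be a cutoff function equal to $1$ on $B_j$ and supported in $2B_j$. Put $\mathsf G=\widehat{\cA u}$ and $\epsilon_j=\int_{3B_j}\cV$. By Lemma \ref{wt}, $\sum\epsilon_j=o(t)$. Note that $1+J^{-2\alpha}\le C\ell^{-N}\epsilon_j$ on $3B_j$. On $2B_j$,
\[
\hat K_j=\mathsf G-f(\hat u)-\lambda J^{-2\alpha}\hat u-k,\qquad k=\hat K_*+(b(\xi)+\mu^a\bc_0)\cdot\hat e,
\]
and $|k|+\ell|\nabla k|\le C(1+J^{-2\alpha})$. Multiply by $\chi\cL_X\hat u$ and integrate by parts, using $|\hat u|\le U_j+C$. The term with $f$ is $-\frac1p\int|\hat u|^pX\cdot\nabla\chi=O(\ell^N)$. The term with $k$ is $O(\epsilon_j)$. The term with $\lambda$ is at most $C_0\lambda\mu^{2\alpha}L|j|^{-4\alpha}$ in absolute value. By \eqref{der}, \eqref{conf} and \eqref{sizes},
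\begin{equation}\label{step}
\Big|\dot F+\int\chi\mathsf G\,\cL_Xh\Big|\le C\epsilon_j+(C_0\ve_*+o(1))\,t\,|j|^{-4\alpha},\qquad h=\hat u-\hat\Gamma(\chi\mathsf G).
\end{equation}

By \eqref{struct},
\[
h=J^{-a}(w_\xi-\cH g)+\sum_{k\ne j}U_k-\sigma+\hat\Gamma\big(R1_{S^N\setminus3B_j}\big)+\hat\Gamma R_j,\qquad R_j=R1_{3B_j}+U_j^{p-1}-\chi\mathsf G.
\]
We estimate these terms on $2B_j$ in the norm $\sup(|\cdot|+\ell|\nabla\cdot|)$.
\begin{itemize}
\item The first term equals $\sigma t_0\varrho_0^{-s}+O((\bar r+\mu^a/A)|j|^{-s})$.
\item The second equals $\sigma\sum_{k\ne0,j}t_k\varrho_k^{-s}+O(\ell^2)$.
\item On $B_j$ we have $R_j=\sigma^{p-1}-\sum_{k\ne j}U_k^{p-1}-\widehat{\cA w_\xi}=O(1+J^{-2\alpha})$. It follows that $|R_j|\le C\ell^{-N}\epsilon_j(1+\varrho_j/\ell)^{-N-2\alpha}$ everywhere. So $\hat\Gamma R_j=O(\epsilon_j/t)$.
\end{itemize}
The remaining potential is controlled by \eqref{far}. Thus $h=\sigma\Phi_j+h_j$ on $2B_j$, with
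\begin{equation}\label{hj}
\max_j\sup_{2B_j}|h_j|\to0,\qquad\ell\sum_{j\ge1}\sup_{2B_j}|\nabla h_j|\to0.
\end{equation}

Next, $|\mathsf G-U_j^{p-1}|\le C\cV$ on $2B_j$. The function $U_j^{p-1}$ is radial about $\omega_j$ and is at most $Ct\ell^{4\alpha}(\ell^2+\varrho_j)^{-N-2\alpha}$. Evaluating $U_j=\hat\Gamma U_j^{p-1}$ at $-\omega_j$ gives $\int U_j^{p-1}=\sigma t_j/\gamma+o(t\ell)$.

The function $\psi=\cL_X\Phi_j$ satisfies $\ell^i|\nabla^i\psi|\le C$ on $2B_j$ for $i\le2$. Expand it at $\omega_j$. The linear term integrates to zero against $U_j^{p-1}1_{B_j}$. The quadratic term and the tail contribute $O(t\ell^{2\alpha}\log m)=o(t\ell)$. Therefore
\[
\int\chi\mathsf G\,\cL_Xh=\frac{\sigma^2}\gamma\,t_j\,\cL_X\Phi_j(\omega_j)+O(\epsilon_j)+o(t\ell)+O\big(t\sup_{2B_j}|\cL_Xh_j|\big).
\]
For the dilation, $\cL_X\Phi_j(\omega_j)=a\Phi_j(\omega_j)$, and \eqref{step} gives the estimate for $\partial_{t_j}$. For rotations $\dv X=0$, so only $\nabla h_j$ appears. Summing over $j$ and using \eqref{hj} gives the estimate for the $\nabla_{\omega_j}$.

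\emph{The index $j=0$.} The variation $\dot\mu=\mu$, that is $\dot t_0=at_0$, moves all the charts by $X=y-x$. The source $\hat K$ is negligible and vanishes on $B_0$. By \eqref{mass} and \eqref{far}, $\|K\|_1=o(\mu^a)$, so $\int K\cL_Xw_\xi=o(t)$. Outside $B_0$ we have $\cL_Xw_\xi=aA(1+O(\bar r))$. Now \eqref{der}, \eqref{Poh} and \eqref{rho} yield
\[
-\dot F=\frac{\sigma^2}\gamma\,at_0\Phi_0(\omega_0)+\alpha\lambda\int\chi_0v^2+o(t).
\]
Lemma \ref{M} and \eqref{sizes} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loc}]
By the submersion property, the derivatives of $F$ in $\mu$ and in $t_j,\omega_j$ $(j\ge1)$ vanish. On the unit ball, $u^{(j)}\to U$ and $u^{(*)}\to-U$ in $L^1$. In chart $j$, suitably normalized rotations of $S^N$ converge to translations. Integrate by parts in \eqref{der} and use the invertibility of $(\int\kappa_kZ_l)$. This gives first $\bc_j=0$ for $j\ge1$, and then $|\bc_*|\le C\mu|\nabla_xF|$. It also gives
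\begin{equation}\label{d2}
\int K_*\cL_{y-x}u=0,\qquad\dot F=-\int K_*\,\dot x\cdot\nabla u+(b(\xi)+\mu^a\bc_0)\cdot\dot\xi.
\end{equation}

Let $\dot w=\partial_\xi w_\xi\cdot\dot\xi$. It satisfies $\cA\dot w=(f'(w_\xi)+\lambda)\dot w+\dot b\cdot e$ and $\int e\dot w=\dot\xi$. Test the equation of $v$ with $\dot w$ and use $\int ev=0$. We get
\[
\mu^a\bc_0\cdot\dot\xi=-\int(\rho+K_*)\dot w.
\]
Now take
\[
X=\dot x+k(y-x)+X_2,\qquad k=-\frac{\dot A}{aA},\qquad X_2=2(\mathbf b\cdot(y-x))(y-x)-|y-x|^2\mathbf b.
\]
The choice of $k$ makes $\cL_Xw_\xi+\dot w$ vanish at $x$. Its gradient at $x$ is $2aA\mathbf b$ plus a term of size $O(A)$ that does not depend on $\mathbf b$. So a bounded choice of $\mathbf b$ gives
\[
|\cL_Xw_\xi+\dot w|\le CA|y-x|^2\quad\text{for }|y-x|\le2r_1.
\]
By \eqref{rho} and \eqref{small},
\[
A\int|\rho|\,|y-x|^2\le Ct\bar r^2+C\int v^2|y-x|^2=o(M).
\]
Moreover $\int(1-\chi_0)\rho\dot w=O(\mu^s)$. The integrals $\int K_*\cL_{X_2}u$ and $\int K_*(\cL_Xw_\xi+\dot w)$ are $O(\mu|\bc_*|)$. Combining these facts with \eqref{d2}, \eqref{Poh} and \eqref{small}, we find
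\[
\dot F=b(\xi)\cdot\dot\xi-\alpha\lambda kM+o(M)+O(\mu|\bc_*|).
\]
Taking $\dot\xi=0$ gives $|\nabla_xF|\le CM+C\mu^2|\nabla_xF|$. Hence $\mu|\bc_*|\le C\mu^2M$, and \eqref{locf} follows.
\end{proof}

\section{Existence of infinitely many solutions}

We use four standard properties of the Conley index \cite{Co}; see also \cite{Ch}. It is unchanged under a homotopy of flows that have a common isolating neighborhood. Its $\Z_2$-homology for a product flow is the tensor product of those of the factors. It is trivial if the invariant set is empty. At an isolated critical point of a negative gradient flow, its homology is given by the critical groups.

\begin{proof}[Proof of Theorem \ref{T3}]
A variation $\dot z$ gives $\dot t_j=t\dot\tau_j$ and $|\dot\omega_j|\le C_0\ell\|\dot z\|_1$. By Proposition \ref{grad},
\[
|d_z(\tilde F-\cF)[\dot z]|\le(C_0\ve_*+o(1))\,t\,\|\dot z\|_1.
\]
Use the coordinates $(z_+,z_-)$ and the inner product of Lemma \ref{ring}. We can then fix $\ve>0$ and $\ve_0>0$, depending only on $N,\alpha$, with the following property. If $\ve_*\le\ve_0$ and $m$ is large, then
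\begin{equation}\label{saddle}
\|t^{-1}\nabla_z\tilde F-(z_+,-z_-)\|_\infty\le\ve/2\quad\text{for }z\in\mathcal Z:=\{\|z_+\|_\infty\le\ve,\ \|z_-\|_\infty\le\ve\}.
\end{equation}
We claim that $F$ has a critical point in $\cP'=\cB\times SO(N)\times\mathcal Z$. Suppose not.

\emph{Step 1.} At every point of $\cP'$ there is a tangent vector $\mathbf v$ with $dF[\mathbf v]<0$ and with these properties:
\begin{itemize}
\item[(a)] $\|\mathbf v_z-(-z_+,z_-)\|_\infty<\ve$.
\item[(b)] In case (I), $\mathbf v_x$ points strictly out of $D$ if $x\in\partial D$. In case (II), $\mathbf v$ points strictly outward through each face of $\cB$ that contains $(\xi,x)$.
\item[(c)] In case (I), $|\mathbf v_\xi+\nabla I_w(\xi)|<Ct$.
\end{itemize}
Take $\mathbf v_z=-t^{-1}\nabla_z\tilde F$ and $\mathbf v_O=-\nabla_OF$. In case (I), take also $\mathbf v_\xi=-\nabla_\xi F$. Then (a) follows from \eqref{saddle}, and (c) follows from \eqref{der} and Proposition \ref{grad}. Away from the faces in (b), use the negative gradient in the remaining variables. On those faces, if $(\nabla_zF,\nabla_OF)\ne0$, use a sufficiently short outward vector. At all other points of those faces, Proposition \ref{loc} applies.

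In case (I), it gives
\[
\nabla_xF=\frac{\alpha\lambda}aM\Big(\frac{\nabla w_\xi(x)}{A}+o(1)\Big).
\]
So the outward vector $\mathbf v_x=-\nabla w(x)$ decreases $F$.

In case (II), it gives
\[
\dot F=-\nu^4\frac{\dot\nu}\nu+\frac{\alpha\lambda}aM\Big(\frac{\dot\nu}\nu+\frac{\dot\Psi}\Psi\Big)+o(\nu^4+M),
\]
and $M$ is comparable to $t^2\nu^{-2}\log m$. Thus $\partial_\nu F<0$ at $\nu=t^{1/4}$, and $\partial_\nu F>0$ at $\nu=t^{2/5}$. Whenever $\partial_\nu F\ne0$, we move $\nu$ so as to decrease $F$, and add a short vector that decreases $\Psi$ if $\Psi=\beta$. This satisfies (b). If $\partial_\nu F=0$, we are only on the face $\Psi=\beta$, and $\nu^4$ is comparable to $M$. Then $-\nabla\Psi$ points outward and decreases $F$.

\emph{Step 2.} The conditions of Step 1 are open and convex. A partition of unity gives a smooth vector field $\mathbf v$ near $\cP'$ that satisfies them all. Since $F$ strictly decreases along it, no complete orbit stays in $\cP'$.

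On the other hand, $\cP'$ is an isolating neighborhood for every field that satisfies (a)--(c). Conditions (a) and (b) prevent a complete orbit in $\cP'$ from touching the corresponding faces. Suppose that in case (I) such orbits touched $|\xi|=r_0$ for arbitrarily large $m$. By (c) and the Arzel\`a--Ascoli theorem, we would obtain a complete orbit of $-\nabla I_w$ in $\{|\xi|\le r_0\}$ that touches the boundary. This is impossible, because $0$ is the only critical point there.

Join $\mathbf v$ linearly to a product field that satisfies (a)--(c). Its $z$-component is $(-z_+,z_-)$, its $O$-component is zero, and in case (I) its $\xi$-component is $-\nabla I_w$. Up to a shift of degree, the homology of its Conley index is
\[
C_*(I_w,0)\otimes H_*(D,\partial D)\otimes H_*(SO(N))\qquad\text{or}\qquad H_*(\cB,\partial\cB)\otimes H_*(SO(N)),
\]
in cases (I) and (II) respectively. Neither vanishes, since $D$ and $\cB$ are nonempty compact manifolds with boundary. So $\mathbf v$ has a complete orbit in $\cP'$. This contradiction proves the claim.

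\emph{Step 3.} At a critical point, Proposition \ref{loc} gives $K=0$. Then \eqref{der} gives $b(\xi)+\mu^a\bc_0=0$. So $u_m=u$ solves \eqref{P}. In both cases $\xi\to0$ as $m\to\infty$; in case (I) this is because $b(\xi)\to0$. By \eqref{struct}, $u_m$ changes sign.

It remains to compute $\int|\hat u|^p$. Each $B_j$ with $j\ge1$ contributes $\int U^p+O(t)$. The ball $B_0$ contributes $\int|w|^p+o(1)$. The rest of the sphere contributes $\sigma^p|S^N|+o(1)=\int U^p+o(1)$. Since $mt\to0$ and $I(u_m)=\frac\alpha N\int|u_m|^p$, we conclude that $I(u_m)=I(w)+mE_0+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
In both theorems $\alpha>\frac12$. If $N=4\alpha$ and $\lambda$ is an eigenvalue, apply case (II) of Theorem \ref{T3}. In every other case, suppose that \eqref{P} has finitely many solutions. Lemma \ref{link} gives an isolated solution $w\ne0$ with $C_*(I,w)\ne0$. If $N=6\alpha$, then $q=1$, and testing the equation with $w$ gives $\|w\|_\infty\ge\lambda_1^\alpha-\lambda$. So $\lambda\le\ve_0\|w\|_\infty$ if we take $c_N=\ve_0/(1+\ve_0)$. Case (I) of Theorem \ref{T3} now produces solutions with unbounded energy, a contradiction.
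\end{proof}

\appendix

\section{A linear problem around the ring}

We keep $W$ and $V$ from the proof of Proposition \ref{red}. Let $\mathcal C\phi=d$ stand for the conditions
\[
\int\kappa\,\phi^{(*)}=d_*,\qquad\mu^{-a}\int e\phi=d_0,\qquad t^{-1}\int\kappa\,\phi^{(j)}=d_j\quad(1\le j<m).
\]

\begin{Lemma}\label{lin}
For large $m$, the problem
\[
\hat\phi=\hat G\big(V\hat\phi+h+\hat K+\mu^a\bc_0\cdot\hat e\big),\qquad\mathcal C\phi=d,
\]
has a unique solution, and
\[
\|\hat\phi\|_\infty+\max|\bc|\le C\big(\sup|h|/\cV+\max|d|\big).
\]
If $h$ is negligible, $d$ is bounded and $d_*\to0$, then $\bc_*\to0$ and $|\hat\phi|\le C\Upsilon+o(1)$.
\end{Lemma}

\begin{proof}
\emph{Step 1.} Consider a sequence of solutions with $m\to\infty$ and $\|\hat\phi\|_\infty+\max|\bc|\le C$. Assume that $h$ is negligible and $d_*\to0$. The total source $\mathsf h$ in the equation satisfies $|\mathsf h|\le C\cV$. By Lemma \ref{wt}, it is the sum of a bounded function and one that tends to zero in $L^1$.

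By \eqref{GG}, along a subsequence $\hat\phi$ converges in $L^1$ to a bounded function $\psi$, and $\bc_*$ converges. We have $V\to f'(\sigma)$ in measure. The sources $\sum_{j\ge1}\hat K_j$ and $\mu^a\bc_0\cdot\hat e$ tend to zero in measure. So $\psi=\hat\Gamma(f'(\sigma)\psi+\hat K_*)$ and $\int\kappa\psi^{(*)}=0$. By \eqref{nd}, $\psi=0$ and $\bc_*\to0$.

Thus $\mathsf h$ is negligible. By Lemma \ref{wt}, $|\hat\phi|\le C\Upsilon+o(1)$. Moreover, on $B_j$,
\begin{equation}\label{own}
\hat\phi=\hat G(\mathsf h1_{B_j})+o(1).
\end{equation}

\emph{Step 2.} If the a priori estimate fails, there is a sequence with $\|\hat\phi\|_\infty+\max|\bc|=1$ and $\sup|h|/\cV+\max|d|\to0$. Step 1 applies to it. Let $j=j(m)$ be any sequence of indices.

Suppose that $j\ge1$. In chart $j$, the functions $t^{-1}\phi^{(j)}$ are bounded, and the potential $V$ converges locally uniformly to $f'(U)$. Use \eqref{own}, \eqref{GG} and the bound \eqref{core}; in case (II) the extra term $\mathcal W$ has potential $o(1)$ on $B_j$. We find that a subsequence converges locally uniformly to a solution of the system in \eqref{nd}. So the limit is zero and $\bc_j\to0$.

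Suppose that $j=0$, and let $(\xi,x)\to(\xi_\infty,x_\infty)$. In the original variable, $|\mu^{-a}\phi|\le C|y-x|^{-s}$. On $B_0$, $W$ is bounded and $|W-w_\xi|\le C\mu^a|y-x|^{-s}$. By \eqref{own}, a subsequence of $\mu^{-a}\phi$ converges, locally uniformly in $\overline\Omega\setminus\{x_\infty\}$, to a function $\psi$ with
\[
|\psi|\le C|y-x_\infty|^{-s},\qquad\psi=G\big((f'(w_{\xi_\infty})+\lambda)\psi+\lim\bc_0\cdot e\big),\qquad\int e\psi=0.
\]
Iterating the integral equation shows that $\psi$ is bounded. By \eqref{nd0}, $\psi=0$ and $\bc_0\to0$.

Hence $\max|\bc|\to0$, and $\hat\phi\to0$ uniformly on $\bigcup_j\{\varrho_j\le T\delta_j\}$ for every $T$. Since $|\hat\phi|\le C\Upsilon+o(1)$, we get $\|\hat\phi\|_\infty\to0$. This contradiction proves the estimate. Existence follows from the Fredholm alternative, and the last assertion follows from Step 1.
\end{proof}

\section{The interaction energy of the ring}

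By rotation invariance, $\cF$ depends only on $z$.

\begin{Lemma}\label{ring}
For large $m$ there are an inner product on the space of $z$ and linear coordinates $(z_+,z_-)$, consisting of sequences on $\Z_m$, with the following properties. The sup norm of $(z_+,z_-)$ is equivalent to $\|z\|_\infty$, with constants depending only on $N,\alpha$. If $\|z\|_\infty\le\ve_1$ and $|d\mathcal G(z)[\dot z]-t^{-1}d\cF(z)[\dot z]|\le\epsilon\|\dot z\|_1$ for all $\dot z$, then
\[
\|\nabla\mathcal G(z)-(z_+,-z_-)\|_\infty\le C_0(\epsilon+\|z\|_\infty^2)+o(1).
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: expansion.} For $-m/2<k\le m/2$ with $k\ne0$, put
\[
d_k=2\big|\sin\tfrac{k\ell}2\big|,\qquad P=\frac{\vartheta_{j+k}-\vartheta_j}k,\qquad Q=\frac{\eta_{j+k}-\eta_j}k,\qquad r_j=\sqrt{1-\ell^2|\eta_j|^2}.
\]
Then $|\omega_j-\omega_{j+k}|^2=d_k^2\Lambda_{jk}$, where
\[
\Lambda_{jk}=r_jr_{j+k}\frac{\sin^2(k\ell(1+P)/2)}{\sin^2(k\ell/2)}+\frac{k^2\ell^2}{d_k^2}\Big(|Q|^2+\frac{(Q\cdot(\ell\eta_j+\ell\eta_{j+k}))^2}{(r_j+r_{j+k})^2}\Big).
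\]
This is a smooth function of $(P,Q,\ell\eta_j,\ell\eta_{j+k})$ near zero and of $k\ell\in[-\pi,\pi]$. We have
\[
\frac\cF t=\sum_j(1+\tau_j)-\frac12\sum_{j,k}td_k^{-s}(1+\tau_j)(1+\tau_{j+k})\Lambda_{jk}^{-s/2}.
\]
The weights $td_k^{-s}$ sum to $1$, are at most $C_0|k|^{-s}$, and converge to $|k|^{-s}/(2\zeta)$. The terms linear in $z$ cancel, since $\sum_jP=0$.

The quantities $P$ and $Q$ are averages of $\vartheta'$ and $\eta'$. So $|P|+|Q|\le\|z\|_\infty$ and $\sum_j(|\dot P|+|\dot Q|)\le\|\dot z\|_1$. Taylor's formula and dominated convergence in $k$ give
\begin{equation}\label{tay}
|t^{-1}d\cF(z)[\dot z]-d\mathcal Q(z)[\dot z]|\le(C_0\|z\|_\infty^2+o(1))\|\dot z\|_1,
\end{equation}
where, with the sequences extended periodically,
\begin{multline*}
-2\zeta\mathcal Q=\sum_{j\in\Z_m}\sum_{k\ge1}k^{-s}\Big[\tau_j\tau_{j+k}-s(\tau_j+\tau_{j+k})P+\frac{s(s+1)}2P^2\\
-\frac s2|Q|^2+\frac s4\ell^2(|\eta_j|^2+|\eta_{j+k}|^2)\Big].
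\end{multline*}

\emph{Step 2: Fourier symbols.} Let $\varphi(\theta)=\sum_{k\ge1}k^{-s-2}(1-\cos k\theta)$, and set
\[
\mathsf A=\varphi'',\qquad\mathsf B=\frac{i\varphi'}{e^{i\theta}-1},\qquad\mathsf D=\frac\varphi{1-\cos\theta}.
\]
Each of these is a sum of averaging multipliers with weights $k^{-s}$. So each has an absolutely convergent Fourier series and equals $\zeta$ at $\theta=0$. Also $\mathsf D>0$. Let them act on sequences as Fourier multipliers at the frequencies $\theta=n\ell$, $|n|\le m/2$.

Let $\bar\tau$ and $\bar\eta$ be the means, regarded as constant sequences. Put
\[
\tau^\circ=\tau-\bar\tau,\qquad\varsigma=\vartheta'-\frac2{s+1}\mathsf D^{-1}\mathsf B^*\tau^\circ.
\]
The terms of $-2\zeta\mathcal Q$ that involve $\tau$ and $\vartheta$ are
\[
\langle\mathsf A\tau,\tau\rangle-2s\langle\mathsf B\vartheta',\tau\rangle+\tfrac{s(s+1)}2\langle\mathsf D\vartheta',\vartheta'\rangle,
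\]
where $\langle\cdot,\cdot\rangle$ is the $\ell^2$ product. Completing the square, we obtain
\begin{equation}\label{diag}
2\zeta\mathcal Q=\langle\mathsf P\tau^\circ,\tau^\circ\rangle+\frac s2\langle\mathsf T\eta',\eta'\rangle-\zeta\langle\bar\tau,\bar\tau\rangle-\frac{s(s+1)}2\langle\mathsf D\varsigma,\varsigma\rangle-\frac{s\zeta}2\langle\ell\bar\eta,\ell\bar\eta\rangle,
\end{equation}
with
\[
\mathsf P=\frac{2s}{s+1}\frac{|\mathsf B|^2}{\mathsf D}-\mathsf A=\frac s{s+1}\frac{(\varphi')^2}\varphi-\varphi'',\qquad\mathsf T=\mathsf D-\frac{\zeta\ell^2}{|e^{in\ell}-1|^2}.
\]

We claim that $\mathsf P>0$. For $\alpha=1$ this is the inequality behind the nondegeneracy theorem of \cite{MW}; here is a proof for all $s>1$. At zero, $\mathsf P=\zeta(s-1)/(s+1)>0$. For $0<\theta<\pi$,
\[
-\varphi'''(\theta)=\sum_{k\ge1}k^{1-s}\sin k\theta=c_s\sin\theta\int_0^\infty\frac{r^{s-2}e^r\,dr}{e^{2r}-2e^r\cos\theta+1}>0,
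\]
where $c_s>0$. The function $(\varphi')^2-2\varphi\varphi''$ vanishes at $0$ and has derivative $-2\varphi\varphi'''>0$. So it is positive on $(0,\pi]$. Since $s/(s+1)>\frac12$ and $\mathsf P$ is even, the claim follows.

The sequence $\eta'$ has only modes with $|n|\ge2$. The term subtracted in $\mathsf T$ is at most $C_0n^{-2}$, and it tends to $\zeta n^{-2}$ for fixed $n$. Hence, on these modes and for large $m$, $\mathsf T\ge c>0$ and $\mathsf T^{-1}-\mathsf D^{-1}=O(n^{-2})$.

\emph{Step 3: uniform bounds.} By Wiener's lemma, $\mathsf D^{-1}$ and $\mathsf P^{-1}$ have absolutely convergent Fourier series. They are therefore bounded on $\ell^1(\Z_m)$ and $\ell^\infty(\Z_m)$, uniformly in $m$. Each projection onto one Fourier mode has norm one. So $\mathsf T^{-1}$ is uniformly bounded too.

Put $z_+=(\tau^\circ,\eta')$ and $z_-=(\bar\tau,\varsigma,\ell\bar\eta)$. The $\ell^\infty$ and $\ell^1$ norms of $(z_+,z_-)$ are uniformly equivalent to $\|z\|_\infty$ and $\|z\|_1$. By \eqref{diag},
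\[
\mathcal Q=\tfrac12\langle\mathcal Mz_+,z_+\rangle-\tfrac12\langle\mathcal Mz_-,z_-\rangle,
\]
where $\mathcal M$ is block diagonal and positive definite, and $\mathcal M^{-1}$ is uniformly bounded on $\ell^\infty$. For the inner product $\langle\mathcal M\cdot,\cdot\rangle$ we have $\nabla\mathcal Q=(z_+,-z_-)$.

The projection onto the space of admissible $(z_+,z_-)$ is uniformly bounded, since in each component it keeps or removes at most three modes. So a linear form bounded by $\epsilon\|\dot z\|_1$ has a gradient of sup norm at most $C_0\epsilon$. With \eqref{tay}, this proves the lemma.
\end{proof}

\end{document}
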